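\documentclass[twoside,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=28mm,bottom=28mm]{geometry}
\usepackage{times}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sO}{\mathcal O}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sP}{\mathcal P}
\newcommand{\sS}{\mathcal S}
\newcommand{\sX}{\mathcal X}
\newcommand{\Mm}{\widetilde{\mathcal M}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
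\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\vol}{vol}

\title{The dominant family of simply connected Godeaux surfaces is not unirational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the birational type of the 8-dimensional family of marked simply connected numerical Godeaux surfaces of Schreyer and Stenger. It is the product of $\PP^3$ with an explicit elliptic Calabi--Yau fivefold. The corresponding component of the Gieseker moduli space carries a non-zero holomorphic 5-form. Hence it is not unirational, unlike all components with non-trivial torsion. Nevertheless, the surfaces defined over $\QQ$ are Zariski dense in it.
\end{abstract}

\tableofcontents

\section*{Introduction}

A numerical Godeaux surface is a minimal complex surface of general type with $p_g=0$ and $K^2=1$. Its torsion group is cyclic of order at most 5. For each non-trivial group the moduli space is irreducible and unirational of dimension 8. This is due to Miyaoka \cite{Miyaoka} and Reid \cite{Reid} for the orders 3, 4 and 5, and to Dias and Rito \cite{DR} for the order 2. In all these cases a general surface can be written down by equations with freely varying coefficients.

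One would like to have such equations for simply connected surfaces as well. The first example was found by Barlow \cite{Barlow}, and Catanese and LeBrun \cite{CL} showed that it has 8 moduli. Schreyer and Stenger \cite{SS1,SS2} constructed a locally complete 8-dimensional family of surfaces deformation equivalent to it, the \emph{dominant family}. A member is obtained from a line in a complete intersection $Q\subset\PP^{11}$ of four quadrics and a solution of a linear system depending on the line. The surfaces come with a \emph{marking}, that is, a numbering of the four base points of $|2K|$. We write $\sM$ for the resulting irreducible component of the moduli space and $\Mm$ for its marked version.

The linear step shows that $\sM$ is uniruled. The birational type of the Fano variety of lines $F_1(Q)$ is left open in \cite{SS1}, and with it the unirationality of $\sM$. We settle both questions.

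\begin{description}
\item[Marked surfaces.] $\Mm$ is birational to $\PP^3\times W$, where $W$ is the Weierstrass fibration \eqref{eq:W} over $(\PP^1)^4$ (Theorem \ref{thm:marked}). The fivefold $W$ has canonical singularities, trivial canonical bundle and $h^i(\sO_W)=0$ for $0<i<5$ (Theorem \ref{thm:CY}).
\item[The moduli space.] A smooth projective model of $\sM$ has $h^{5,0}=1$. Thus $\sM$ is neither unirational nor rationally connected. Its maximal rationally connected quotient is the fivefold $W/S_4$, which has Kodaira dimension 0 (Theorem \ref{thm:main}).
\item[Rational points.] The surfaces defined over $\QQ$ are Zariski dense in $\sM$ (Theorem \ref{thm:dense}).
\end{description}
In particular, no construction with free parameters can produce the general surface of $\sM$. A unirational family through a very general surface has at most 3 moduli.

The proof starts from the observation that a general line in $Q$ determines four involutions of $\PP^1$, together with a fixed point of the product of any three of them. The Gram matrix of the involutions leads to the equation of $W$ (Section \ref{sec:lines}). The canonical class of $W$ is trivial by adjunction. This alone says little, since a badly singular variety with trivial canonical class can be rational. The main step is to show that the volume form of $W$ is square integrable (Section \ref{sec:CY}). In Sections \ref{sec:moduli} and \ref{sec:points} we return to the surfaces.

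The closest earlier work is the study of $F_1(Q)$ and its torus action in \cite[Section 4]{SS1}. The accompanying package \cite{SSM2} computes a model of the torus quotient as an anticanonical hypersurface in a toric variety, and rational points on a divisor in it. Szab\'o \cite{Szabo} has recently used the dominant family, described by a five-valued system of parameters, to construct new surfaces with $p_g=0$. From \cite{SS1,SS2} we take the construction of the family, as stated in Section \ref{sec:prelim}. It relies on computer algebra, whereas the arguments given here do not.

\section{Preliminaries}\label{sec:prelim}

We work over $\CC$ and keep track of what is defined over $\QQ$. Our conventions are as follows.
\begin{itemize}
\item $X$ is a marked numerical Godeaux surface: $|2K_X|$ has no fixed part and has four distinct base points $p_0,\dots,p_3$.
\item $R(X)$ is its canonical ring. It is a module over $S=\CC[x_0,x_1,y_0,\dots,y_3]$, where the $x$'s are a basis of $R(X)_2$ and the $y$'s a basis of $R(X)_3$.
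\item Indices $i,j,k,l$ occurring together are distinct elements of $\{0,1,2,3\}$.
\item The numbers $h^{p,0}$ and the Kodaira dimension of a variety are those of a smooth projective model.
\end{itemize}

The variety $Q\subset\PP^{11}$, with coordinates $a_{ij}$, is the irreducible complete intersection of the quadrics
\begin{align*}
q_0&=a_{12}a_{13}-a_{21}a_{23}+a_{31}a_{32}, &
q_1&=a_{02}a_{03}-a_{30}a_{32}+a_{20}a_{23},\\
q_2&=a_{10}a_{13}-a_{01}a_{03}+a_{30}a_{31}, &
q_3&=a_{01}a_{02}-a_{10}a_{12}+a_{20}a_{21}.
\end{align*}
Thus $q_k=\sum_{i\ne k}\pm a_{ij}a_{il}$. Let $L\subset\CC^{24}$ be the set of tuples $a=(a_{ij})$ of linear forms in $x_0,x_1$ with $q_k(a)=0$ for all $k$. Its elements of rank 2 are the parametrized lines in $Q$.

The $S$-module $R(X)$ is generated by 1, four elements $z_0,\dots,z_3$ of degree 4 and three elements of degree 5. The sequence $x_0,x_1$ is regular on it. A \emph{standard resolution} \cite[Section 3]{SS1} is a minimal free resolution
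\[
0\leftarrow R(X)\leftarrow F_0\xleftarrow{d_1}F_1\xleftarrow{d_2}F_1^*(-17)\xleftarrow{d_1^t}F_0^*(-17)\leftarrow0
\]
with $d_2$ skew-symmetric, which reduces modulo $x_0,x_1$ to a fixed complex $\bar F^{(0)}\oplus\bar F^{(1)}\oplus\bar F^{(2)}$. Here $\bar F^{(0)}$ is the multigraded resolution of $\CC[y]/(y_iy_j\mid i<j)$ and $\bar F^{(2)}$ is its dual. The complex $\bar F^{(1)}$ is the sum of the Koszul complexes on $(y_j)_{j\ne i}$ with generators $z_i$. We have
\[
F_0=S\oplus S(-4)^4\oplus S(-5)^3,\qquad F_1=S(-6)^6\oplus S(-7)^{12}\oplus S(-8)^8,
\]
and accordingly
\[
d_1=\begin{pmatrix} b_0+\ast&\ast&\ast\\ a&b_1&c\\ 0&e&b_2\end{pmatrix},\qquad
d_2=\begin{pmatrix} o&n&b_3\\ -n^t&b_4&p\\ -b_3^t&-p^t&0\end{pmatrix}.
\]
The blocks $b_0,\dots,b_4$ are fixed matrices in $y$, with $b_0$ quadratic and the others linear. The blocks $a,e,p$ are linear in $x$, the blocks $c,n$ are quadratic in $x$, and $o$ is bilinear in $x$ and $y$. We put $s=(c,n,o)$.

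\begin{theorem}[Schreyer--Stenger; {\cite[Sections 2, 3, 5]{SS1}, \cite[Section 1]{SS2}}]\label{thm:SS}
\leavevmode
\begin{enumerate}
\item[(a)] Every marked surface $X$ has a standard resolution. The canonical model of $X$ is the normalization of the support of $R(X)$ in $\PP(2^2,3^4)$, and $p_i$ maps to the coordinate point of $y_i$.
\item[(b)] The first six columns of $d_1$ are relations
\begin{equation}\label{eq:six}
y_iy_j+a_{ij}z_i+a_{ji}z_j+(\text{a cubic form in }x_0,x_1)=0
\end{equation}
with $a=(a_{ij})\in L$. The blocks $e,p$ are linear functions of $a$, and $s$ satisfies a homogeneous linear system depending on $a$. A change of bases which does not affect $a$ brings $s$ into a normal form. The solutions in normal form constitute a vector space $\sS(a)$, the kernel of a matrix depending polynomially on $a$. All this is defined over $\QQ$.
\item[(c)] Let $a$ parametrize a general line through a general point of $Q$. Then $\dim\sS(a)=4$, and a general $s\in\sS(a)$ gives a standard resolution of a simply connected marked numerical Godeaux surface. These surfaces form a locally complete family with 8 moduli.
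\end{enumerate}
\end{theorem}

The varieties $\Mm$ and $\sM$ are the closures of the family in (c) in the moduli spaces of marked and of unmarked surfaces. We call $(a,s)$ \emph{admissible} if it belongs to a standard resolution of a marked surface. Let $\sX(a)$ be the set of isomorphism classes of marked surfaces which have a standard resolution with the given $a$.

If all $a_{ij}$ are non-zero, we write $t_{ij}\in\PP^1$ for the zero of $a_{ij}$ and call $t=(t_{ij})$ the \emph{configuration} of $a$.

\begin{lemma}\label{lem:intrinsic}
The marked surface $X$ determines each $y_i$ up to a factor, each $z_i$ up to a factor and a quadratic form in $x_0,x_1$, and each $a_{ij}\in R(X)_2$ up to a factor. In particular, it determines the configuration up to $\PGL_2$, and renumbering the base points permutes the indices.
\end{lemma}

\begin{proof}
The section $y_i$ vanishes at $p_j$ for $j\neq i$, and not at $p_i$. The same holds for $z_i$, because $y_jz_i\in(x_0,x_1)$ and $|4K_X|$ has no base points. Since the $z_i$ and the quadratic monomials in $x$ are a basis of $R(X)_4$, the first two claims follow. The elements $1,z_0,\dots,z_3$ are linearly independent modulo the regular sequence $x_0,x_1$, hence linearly independent over $\CC[x_0,x_1]$. So \eqref{eq:six} gives the claim on $a_{ij}$.
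\end{proof}

\begin{remark}
Reading \eqref{eq:six} modulo the square of the maximal ideal of $p_i$, we see that $a_{ij}=0$ is the bicanonical curve which is tangent at $p_i$ to the tricanonical curve $y_j=0$.
\end{remark}

Let $T\subset\Gm^{12}$ be the image of $\Gm^4$ under $(\tau_i)\mapsto(\tau_i\tau_j^2)_{ij}$. This is a split torus of dimension 4 which contains the scalars and acts on $L$; compare \cite[Section 4]{SS1}.

\begin{lemma}\label{lem:action}
The set $\sX(a)$ depends only on the orbit of $a$ under $\GL_2\times T$. Moreover, replacing $y_i,z_i$ by $\tau y_i,\tau^2z_i$ and rescaling the bases turns a standard resolution with data $(a,s)$ into one with data $(a,\tau^2s)$.
\end{lemma}

\begin{proof}
The group $\GL_2$ changes the basis $x_0,x_1$. For $T$, let $\epsilon_0,\dots,\epsilon_3$ be the basis of $\ZZ^4$ and give $y_i$ the weight $2\epsilon_i$ and $z_i$ the weight $\epsilon_i$. The fixed complex is then $\ZZ^4$-graded in such a way that the weights of dual basis elements add up to $2\sum\epsilon_i$. Rescaling the variables and bases by these characters of $\Gm^4$ therefore preserves standard resolutions. By \eqref{eq:six} it multiplies $a_{ij}$ by $\tau_i\tau_j^2$.

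For the last claim give $x$ the weight 0 and $y$ the weight 1. Give the three summands of $F_0$, $F_1$ and $F_1^*$ the weights $(0,2,3)$, $(2,3,4)$ and $(5,4,3)$. The corresponding rescaling leaves $a,e,p,b_0,\dots,b_4$ unchanged and multiplies $c,n,o$ by $\tau^2$.
\end{proof}

\section{Lines in $Q$ and involutions of $\PP^1$}\label{sec:lines}

\begin{notation}\label{not:g}
For variables $g_0,\dots,g_3$ and $m=1,2,3$ we put
\[
E=g_0+g_1+g_2+g_3,\quad G=g_0g_1g_2g_3,\quad A_m=2(g_0+g_m)-E,\quad \Pi=A_1A_2A_3 .
\]
Let $B=(\PP^1)^4$ have affine coordinates $r_0,\dots,r_3$. On $B$ we set
\[
g_i=\frac1{1-r_i^2}.
\]
Then $E$, $G$ and the $A_m$ are sections of $\sL=\sO_B(\sum_i\{r_i^2=1\})\cong\omega_B^{-1}$, and $\Pi-16G$ is a section of $\sL^3$. Hence
\begin{equation}\label{eq:W}
\eta^2=(\xi-A_1^2)(\xi-A_2^2)(\xi-A_3^2)+(E\xi-\Pi+16G)^2,
\end{equation}
with $\xi$ in $\sL^2$ and $\eta$ in $\sL^3$, defines a projective Weierstrass fibration $\pi\colon W\to B$ over $\QQ$.
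\end{notation}

In this section we identify $W$ with the quotient of the main component of $L$ by $\GL_2\times T$.

\subsection{Regular lines}

We call $a\in L$ \emph{regular} if all $a_{ij}$ are non-zero and, for each $k$, the three binary quadrics $a_{ij}a_{il}$ $(i\ne k)$ have no common zero. Since $q_k(a)=0$, they then span a pencil without base points. The involution $\sigma_k\in\PGL_2$ of this pencil satisfies
\begin{equation}\label{eq:inv}
\sigma_k(t_{ij})=t_{il}.
\end{equation}
It depends only on the configuration.

\begin{lemma}\label{lem:torus}
Two regular elements of $L$ have the same configuration if and only if they lie in one $T$-orbit.
\end{lemma}

\begin{proof}
Suppose that $a'_{ij}=\lambda_{ij}a_{ij}$. The linear relation between the three terms of $q_k(a)$ is unique up to a factor, so $\mu_k=\lambda_{ij}\lambda_{il}$ depends only on $k$. For $\lambda_{ij}=\tau_i\tau_j^2$ we get $\mu_k=\prod_{i\ne k}\tau_i^2$, and this formula defines an isogeny of $\Gm^4$. After dividing by an element of $T$ we may thus assume that all $\mu_k=1$. Then $\lambda_{ij}$ is a sign which depends only on $i$, and such an element lies in $T$. The converse is clear.
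\end{proof}

An irreducible component of $L$ is called \emph{covering} if it dominates the affine cone over $Q$ under $a\mapsto a(1,0)$. This map is surjective on $L$, so covering components exist. They have dimension at least 12, as $L$ is defined by 12 equations.

\begin{lemma}\label{lem:regular}
A general element of a covering component is regular.
\end{lemma}

\begin{proof}
Fix a general point $a^\circ$ of the cone and write $a_{ij}=a^\circ_{ij}(x_0-t_{ij}x_1)$. Let $\beta_{ik}=\pm a^\circ_{ij}a^\circ_{il}$ be the terms of $q_k(a^\circ)$. Up to signs, $a^\circ\mapsto\beta$ is an isogeny of $\Gm^{12}$. So the $\beta_{ik}$ are general subject to $\sum_{i\ne k}\beta_{ik}=0$. The fiber of $L$ over $a^\circ$ is defined in $\CC^{12}$ by
\[
\ell_k:=\sum_{i\ne k}\beta_{ik}(t_{ij}+t_{il})=0,\qquad f_k:=\sum_{i\ne k}\beta_{ik}t_{ij}t_{il}=0\qquad(k=0,\dots,3).
\]
Its components have dimension at least 4 and are invariant under simultaneous translation and scaling of the $t_{ij}$. It suffices to show that each of them contains a regular element.

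Suppose that one does not. By symmetry we may assume that regularity fails on it for $k=0$. Call $t_{ij}$ \emph{inner} if $i,j\ne0$. For each $i=1,2,3$ we can select one inner coordinate $t_{ij}$ so that the three selected coordinates agree on the component. Translate their common value to 0 and projectivize. We obtain a projective variety $C$ of dimension at least 2.

The other three inner coordinates satisfy $\ell_0=0$, and any two of them are independent modulo this equation. The equations $\ell_1,\ell_2,\ell_3$ can be solved for $t_{10},t_{20},t_{30}$, since their determinant is $\beta_{21}\beta_{32}\beta_{13}+\beta_{31}\beta_{12}\beta_{23}\ne0$. Hence $C$ lies in a $\PP^4$ whose coordinates are $t_{01},t_{02},t_{03}$ and two inner ones.

The variety $C$ meets the plane on which all inner coordinates vanish. On this plane $f_1,f_2,f_3$ are non-zero multiples of $t_{02}t_{03}$, $t_{01}t_{03}$, $t_{01}t_{02}$. After permuting $1,2,3$ we may assume that $C$ contains the point $t_{01}=1$, $t_{02}=t_{03}=0$ of the plane. At this point $\beta_{21}t_{20}+\beta_{31}t_{30}=0$. Both terms are non-zero, because otherwise $\ell_2=\ell_3=0$ would give $\beta_{02}\beta_{13}=\beta_{03}\beta_{12}$. In the chart $t_{01}=1$ the differentials at the point are
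\begin{align*}
df_1&=\beta_{21}t_{20}\,(dt_{23}-dt_{32}),\\
df_2&=\beta_{02}\,dt_{03}+\beta_{12}t_{10}\,dt_{13}+\beta_{32}t_{30}\,dt_{31},\\
df_3&=\beta_{03}\,dt_{02}+\beta_{13}t_{10}\,dt_{12}+\beta_{23}t_{20}\,dt_{21}.
\end{align*}
So $f_2=f_3=0$ is a smooth surface germ with the two inner coordinates as local parameters. It must be the germ of $C$, and $f_1$ vanishes on it. From $df_1=0$ we see that both $t_{23}$ and $t_{32}$ are selected. Then $f_1=\beta_{01}t_{02}t_{03}$, and $t_{21},t_{31}$ are not selected. The formulas for $df_2$ and $df_3$ now show that $dt_{03}$ and $dt_{02}$ are non-zero on the germ. Thus $f_1$ does not vanish on it, a contradiction.
\end{proof}

\subsection{Four involutions}

Let $I\subset\PGL_2$ be the surface of involutions, and let $Z\subset I^4\times(\PP^1)^{12}$ be defined by \eqref{eq:inv}. For fixed $i$, these conditions say that $t_{ik}$ is a fixed point of $\sigma_j\sigma_k\sigma_l$ and that $t_{ij}=\sigma_l(t_{ik})$ and $t_{il}=\sigma_j(t_{ik})$. So a fiber of $Z\to I^4$ is a product of four fixed point sets.

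We represent $\sigma_k$ by a traceless matrix $v_k$. On $\mathfrak{sl}_2$ we use the form $\langle u,v\rangle=\frac12\tr(uv)$, for which $\langle v,v\rangle=-\det v$. The trilinear form $\tr(uvw)$ is alternating. Evaluating it on the Pauli matrices gives
\begin{equation}\label{eq:trace}
\tr(uvw)^2=-4\det\operatorname{Gram}(u,v,w).
\end{equation}
Let $U\subset I^4$ be the dense open set on which any three of the $v_k$ are linearly independent and each $\sigma_j\sigma_k\sigma_l$ has exactly two fixed points. Its preimage $Z_U$ is an \'etale cover of $U$ of degree 16.

For a point of $Z_U$ we scale the $v_k$ so that $\sum v_k=0$. This determines them up to a common factor. Put
\[
g_k=\langle v_k,v_k\rangle,\qquad h_m=\langle v_0+v_m,v_0+v_m\rangle\quad(m=1,2,3).
\]
Then $h_1+h_2+h_3=E$. The Gram matrix of the three vectors $v_0+v_m$ is
\begin{equation}\label{eq:gram}
\begin{pmatrix} h_1&A_3/2&A_2/2\\ A_3/2&h_2&A_1/2\\ A_2/2&A_1/2&h_3\end{pmatrix}.
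\end{equation}
Any three of the $v_k$ have the same Gram determinant $\Delta\neq0$, and \eqref{eq:gram} has determinant $4\Delta$. A common factor $\tau$ multiplies $\Delta$ by $\tau^6$ and $G$ by $\tau^8$. We fix it up to sign by requiring $\Delta=G$, that is,
\begin{equation}\label{eq:cubic}
F:=16(\Delta-G)=4h_1h_2h_3-\sum_{m=1}^3A_m^2h_m+\Pi-16G=0,\qquad \sum_{m=1}^3h_m=E.
\end{equation}

Next let $(i,j,k,l)$ be an even permutation. Let $\mu$ be the eigenvalue of $v_jv_kv_l$ at the fixed point $t_{ik}$, let $\mu'$ be the other eigenvalue, and put
\[
r_i=\frac{\mu-\mu'}{\mu+\mu'}.
\]
A cyclic permutation of $j,k,l$ conjugates the transformation together with its fixed point, so $r_i$ is well defined. An odd permutation replaces the transformation by a conjugate of its inverse and would give $-r_i$. By \eqref{eq:trace},
\begin{equation}\label{eq:r}
1-r_i^2=\frac{4\det(v_jv_kv_l)}{\tr(v_jv_kv_l)^2}=\frac{g_jg_kg_l}{\Delta}=\frac1{g_i},
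\end{equation}
in agreement with Notation \ref{not:g}. Let $W'$ be the set of $(r,h)\in(\CC\setminus\{0,\pm1\})^4\times\CC^3$ which satisfy \eqref{eq:cubic}.

\begin{proposition}\label{prop:Z}
The variety $W'$ is irreducible and birational to $W$ over $\QQ$. The map $(r,h)\colon Z_U\to W'$ is surjective and defined over $\QQ$, and its fibers are free $\PGL_2$-orbits. The variety $Z_U$ is irreducible of dimension 8, and $\dim(Z\setminus Z_U)\le7$.
\end{proposition}

\begin{proof}
The fibers of $W'\to B$ are plane cubics, so every component of the hypersurface $W'$ dominates $B$. A line in such a cubic passes through one of its three points at infinity, so it has the form $h_m=\text{const}$, say with $m=3$. Then \eqref{eq:cubic} forces $h_3=0$ and $A_1^2=A_2^2$. Hence the general fiber is irreducible, and so is $W'$.

Eliminate $h_3$ and put
\begin{equation}\label{eq:xieta}
\xi=A_3^2-4h_1h_2,\qquad \eta=(\xi-A_1^2)h_1-(\xi-A_2^2)h_2 .
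\end{equation}
The equation $F=0$ becomes
\[
(\xi-A_1^2)h_1+(\xi-A_2^2)h_2=E\xi-\Pi+16G .
\]
Subtracting its square from $\eta^2$ gives \eqref{eq:W}. Adding and subtracting $\eta$ recovers $h_1$ and $h_2$ from $\xi$ and $\eta$. So \eqref{eq:xieta} is birational.

The normalized values of $g_k$ and $h_m$ arise from unnormalized ones by multiplication with $\Delta/G$. Hence $(r,h)$ is defined over $\QQ$. Conversely, a point of $W'$ determines the non-degenerate matrix \eqref{eq:gram}. This determines $v_0,\dots,v_3\in\mathfrak{sl}_2$ with sum zero, up to the orthogonal group $\PGL_2\times\{\pm1\}$, and these vectors have $\langle v_k,v_k\rangle=g_k$. By \eqref{eq:r} the corresponding involutions give a point of $U$, and the sign of $r_i$ singles out one of the two fixed points of $\sigma_j\sigma_k\sigma_l$. Thus the fiber is exactly one orbit. An element of $\PGL_2$ commuting with all $\sigma_k$ fixes a projective frame of $\PP(\mathfrak{sl}_2)$, so the orbit is free. Since $Z_U$ has pure dimension 8, it follows that it is irreducible.

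The finite fibers over $I^4\setminus U$ fill a set of dimension at most 7. A fiber is infinite only if some product $\sigma_j\sigma_k\sigma_l$ is the identity. The three factors then lie in a Klein four-group, and these groups form a 3-dimensional family. If this happens for exactly one $i$, we get dimension at most $3+2+1$. If it happens for several $i$, all four involutions lie in one such group, and we get dimension at most $3+4$.
\end{proof}

The torus $T$ is the product of the scalars and the split torus $T'=\{\lambda\in T\mid\lambda_{01}=1\}\cong\Gm^3$. So $\GL_2\times T$ has the same orbits on $L$ as $\Gamma=\GL_2\times T'$.

\begin{theorem}\label{thm:lines}
There is exactly one covering component $L_0\subset L$. The configuration defines a dominant rational map $\rho\colon L_0\dashrightarrow W$ over $\QQ$ whose general fiber is a free $\Gamma$-orbit, and $\rho$ has a rational section over $\QQ$. In particular, the unique component of $F_1(Q)$ whose lines cover $Q$ is birational to $\PP^3\times W$.
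\end{theorem}

\begin{proof}
A covering component is stable under the connected group $\GL_2\times T$. By Lemmas \ref{lem:regular} and \ref{lem:torus}, a dense open part of it maps to $Z$ with $T$-orbits as fibers. The image has dimension at least $12-4$, so it is dense in $Z_U$ by Proposition \ref{prop:Z}. Thus the component contains all elements of $L$ over a general point of $Z_U$, and is the closure of their union. This proves uniqueness, and hence that $L_0$ is defined over $\QQ$. The fibers of $\rho$ are given by Proposition \ref{prop:Z}. The generic fiber is a torsor under $\GL_2\times\Gm^3$ over $\QQ(W)$, and it is trivial by Hilbert's Theorem 90.
\end{proof}

The group $S_4$ acts on $Z_U$ by permuting the indices. It therefore acts on $W'$, and birationally on $W$. A permutation permutes the $r_i$ and multiplies them by its sign. It permutes the $h_m$ as it permutes the three partitions of $\{0,1,2,3\}$ into pairs. The action is faithful, and we write $W/S_4$ for any model of the quotient.

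\section{The Calabi--Yau fivefold}\label{sec:CY}

We study the rational 5-form
\[
\omega=\frac{dr_0}{1-r_0^2}\wedge\dots\wedge\frac{dr_3}{1-r_3^2}\wedge\frac{d\xi}{\eta}
\]
on $W$.

\begin{theorem}\label{thm:CY}
The form $\omega$ is $S_4$-invariant, and it is holomorphic on every smooth projective model of $W$. The variety $W$ is normal with canonical singularities, its dualizing sheaf is generated by $\omega$, and $H^i(W,\sO_W)=0$ for $0<i<5$. In particular, $W$ has Kodaira dimension 0, $h^{5,0}(W)=1$, and $h^{p,0}(W)=0$ for $0<p<5$.
\end{theorem}

The proof occupies this section. To avoid an analysis along the poles of the $g_i$, we make \eqref{eq:W} homogeneous. Regard $g_0,\dots,g_3$ as independent variables of weight 1, replace $G$ in \eqref{eq:W} by a new variable $\delta$ of weight 3, and give $\xi$ the weight 2. The right hand side becomes
\[
\psi=\prod_{m=1}^3(\xi-A_m^2)+(E\xi-\Pi+16\delta)^2,
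\]
which has weight 6.

Put $H=E^2-2\sum g_i^2$, and let $e_1,e_2$ be the first two elementary symmetric functions of the $A_m^2$. The numbers $4g_i$ are the sums $E\pm A_1\pm A_2\pm A_3$ with an even number of minus signs. Taking the sum of their squares and their product, we find
\[
E^2-e_1=2H,\qquad 256\,G=(E^2-e_1)^2-4(e_2-2E\Pi).
\]
Therefore
\begin{equation}\label{eq:psi}
\psi=\xi^3+2H\xi^2+(H^2-64G+32E\delta)\,\xi+256\delta^2-32\Pi\delta .
\end{equation}
A translation of $\xi$ brings $\psi$ into the form $\xi^3+c_4\xi+c_6$ with
\begin{equation}\label{eq:c4c6}
c_4=32E\delta-64G-\tfrac13H^2,\qquad c_6=256\,\delta^2+(\text{terms of degree}\le1\text{ in }\delta).
\end{equation}
Let $\vartheta=4c_4^3+27c_6^2$. At $g=(1,1,1,1)$, $\delta=1$ we have $c_4=128/3$ and $c_6$ is real, so $\vartheta>0$. In particular the general fiber of $\pi$ is smooth.

\subsection{Local estimates}

We write $d\!\vol$ for Lebesgue measure. On $\CC^5$, with coordinates $(g,\delta)$, consider the functions
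\[
J=\int_\CC\frac{d\!\vol(\xi)}{|\psi|},\qquad f=\prod_{i=0}^3(\delta-g_jg_kg_l).
\]
The first is essentially the area of the elliptic curve $\eta^2=\psi$. We need the following classical bound for it.

\begin{lemma}\label{lem:area}
Let $N=\max(|c_4|^{1/4},|c_6|^{1/6})$. For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that $J\le C_\varepsilon N^{-2+12\varepsilon}|\vartheta|^{-\varepsilon}$ wherever $\vartheta\ne0$.
\end{lemma}

\begin{proof}
The substitution $\xi\mapsto N^2\xi$ reduces the claim to $N=1$. The roots of $\xi^3+c_4\xi+c_6$ are then bounded. Their sum is zero, so the largest distance between two of them is bounded away from zero. If $d$ is the smallest distance, the third root thus stays away from the closest pair. Hence $J=O(1+|\log d|)=O(d^{-2\varepsilon})$, while $|\vartheta|=O(d^2)$.
\end{proof}

Let $\nu$ be the order of vanishing along a prime divisor on a smooth variety with a proper birational morphism to $\CC^5$. Its log discrepancy is
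\[
\ld(\nu)=1+\nu(dg_0\wedge\dots\wedge dg_3\wedge d\delta).
\]
We say that $\nu$ \emph{passes through} a point $z\in\CC^5$ if its center contains $z$. We use two standard facts; see \cite[Sections 3 and 8]{Kollar}.
\begin{enumerate}
\item[(F1)] Let $\varphi_m$ be non-zero polynomials and $\alpha_m\geq0$. The product $\prod|\varphi_m|^{-\alpha_m}$ is integrable near $z$ if and only if $\sum\alpha_m\nu(\varphi_m)<2\ld(\nu)$ for all $\nu$ through $z$. It suffices to check the finitely many relevant divisors of one log resolution. So the condition is open in the $\alpha_m$.
\item[(F2)] For $\nu$ through $z$ we have $\nu(\varphi)\le\mult_z(\varphi)\cdot\ld(\nu)$. If $\mult_z(\varphi)=1$ and $\nu$ is exceptional, the inequality is strict.
\end{enumerate}

\begin{lemma}\label{lem:f}
Let $\nu$ pass through $z$. Then:
\begin{enumerate}
\item[(a)] $\nu(f)\le\frac{12}7\ld(\nu)$;
\item[(b)] $\nu(f)\le\frac32\ld(\nu)$ if at least two of the $g_i$ are non-zero at $z$;
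\item[(c)] $\nu(f)\le\ld(\nu)$ if $\delta(z)\ne0$ or $G(z)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d=\nu(\delta)$, $\gamma_i=\nu(g_i)$ and $\gamma=\sum\gamma_i$. Let $u_i=g_jg_kg_l/\delta$, $\kappa_i=\max(0,\nu(u_i-1))$ and $\kappa=\sum\kappa_i$. Then
\[
\nu(f)=\kappa+\Sigma,\qquad\text{where}\quad\Sigma=\sum_{i=0}^3\min(d,\gamma-\gamma_i).
\]
Set $u_i'=u_i-1$ if $\kappa_i>0$, and $u_i'=u_i$ otherwise. We have
\[
\frac{du_0'}{u_0'}\wedge\dots\wedge\frac{du_3'}{u_3'}\wedge\frac{d\delta}\delta
=-3\prod_{\kappa_i>0}\frac{u_i}{u_i-1}\cdot\frac{dg_0\wedge\dots\wedge dg_3\wedge d\delta}{G\,\delta}.
\]
The left hand side has at most a simple pole along any prime divisor. Since $\nu(u_i)=0$ when $\kappa_i>0$, this gives
\[
\ld(\nu)\ge\kappa+d+\gamma .
\]
It remains to compare $\Sigma$ with $d+\gamma$. From $\min(d,\gamma-\gamma_i)\le\frac37d+\frac47(\gamma-\gamma_i)$ we get $\Sigma\le\frac{12}7(d+\gamma)$, which proves (a). In (b) we may assume $\gamma_2=\gamma_3=0$, and then
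\[
\Sigma\le\gamma_1+\gamma_0+2\min(d,\gamma)\le\gamma+\tfrac32d+\tfrac12\gamma=\tfrac32(d+\gamma).
\]
In (c) we have $d=0$ or $\gamma=0$, so $\Sigma=0$.
\end{proof}

\begin{proposition}\label{prop:local}
The function $J/|f|$ is locally integrable on $\CC^5\setminus\{0\}$.
\end{proposition}

\begin{proof}
Fix $z\ne0$. By Lemma \ref{lem:area}, near $z$ the function $J$ is bounded by a multiple of $|c_4|^{-1/2}|\vartheta|^{-\varepsilon}$, and also by a multiple of $|c_6|^{-1/3}|\vartheta|^{-\varepsilon}$. We may take $\varepsilon$ as small as we like. By (F1) it suffices to show that one of the two inequalities
\[
\text{(I)}\quad\nu(f)+\tfrac12\nu(c_4)<2\ld(\nu),\qquad\quad
\text{(II)}\quad\nu(f)+\tfrac13\nu(c_6)<2\ld(\nu)
\]
holds for all $\nu$ through $z$.

\emph{Case 1: $\delta(z)\ne0$ or $G(z)\ne0$.} By \eqref{eq:c4c6} we have $\mult_z(c_6)\le2$. By (F2) and Lemma \ref{lem:f}(c), the left hand side of (II) is at most $\frac53\ld(\nu)$.

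\emph{Case 2: $\delta(z)=G(z)=0$ and $H(z)\ne0$.} Then $c_4(z)\ne0$, and (I) follows from Lemma \ref{lem:f}(a).

\emph{Case 3: $\delta(z)=G(z)=H(z)=0$.} At least two of the $g_i$ are non-zero at $z$, since $H=-g_i^2$ on the $g_i$-axis. So Lemma \ref{lem:f}(b) applies. At $z$ we have $c_4=0$ and
\[
dc_4=32E\,d\delta-64\,dG .
\]
If this vanished, then $E=0$ and two of the $g_i$ would be zero. Up to order, $g=(0,0,\tau,-\tau)$ with $\tau\neq0$, and then $H=-4\tau^2\ne0$. Hence $\mult_z(c_4)=1$. For exceptional $\nu$, (I) now follows from Lemma \ref{lem:f}(b) and the strict inequality in (F2). If $\nu$ is a prime divisor of $\CC^5$, then $\ld(\nu)=1$ and $\nu(c_4)\le1$. Also $\nu(f)\le1$, because $f$ is reduced. So (I) holds for these $\nu$ too.
\end{proof}

\subsection{The volume form}

\begin{proof}[Proof of Theorem \ref{thm:CY}]
We first show that $\omega$ is square integrable. We have $g_i\,dr_i=dg_i/(2r_ig_i)$ and $(r_ig_i)^2=g_i(g_i-1)$. Hence $\int_W|\omega|^2$ is a constant multiple of
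\[
V=\int_{\CC^4}\frac{J(g,G(g))}{\prod_i|g_i(g_i-1)|}\,d\!\vol(g).
\]
The map $(g,\tau)\mapsto(\tau g,\tau^3G(g))$ is an isomorphism from $\{G\ne0\}\times\CC^*$ onto $\{G\delta\ne0\}\subset\CC^5$. Its Jacobian determinant is $-\tau^6G(g)$. It pulls $J$ and $f$ back to
\[
|\tau|^{-2}J(g,G(g))\qquad\text{and}\qquad\tau^{12}\,G(g)^2\prod_i g_i(g_i-1).
\]
So the measure $(J/|f|)\,d\!\vol$ pulls back to the product of the integrand of $V$ with $|\tau|^{-2}d\!\vol(\tau)$. Consider the compact set
\[
K=\bigl\{\,1\le\max(|g_0|,\dots,|g_3|,|\delta|^{1/3})\le2\,\bigr\}\subset\CC^5\setminus\{0\}.
\]
For fixed $g$, the values of $\tau$ mapping into $K$ form an annulus whose radii have ratio 2. Therefore
\[
2\pi\log2\cdot V=\int_K\frac J{|f|}\,d\!\vol,
\]
and this is finite by Proposition \ref{prop:local}. A rational form of top degree on a smooth projective variety is not square integrable near a polar divisor. Hence $\omega$ is holomorphic on every smooth projective model.

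The variety $W$ is a hypersurface in a $\PP^2$-bundle over $B$. Its singular points are singular points of fibers, so they form a set of dimension at most 3. Thus $W$ is Gorenstein and normal. As for any Weierstrass fibration,
\[
\omega_{W/B}=\pi^*\sL,\qquad\pi_*\sO_W=\sO_B,\qquad R^1\pi_*\sO_W=\sL^{-1}=\omega_B .
\]
The divisor of the section $d\xi/\eta$ of $\omega_{W/B}$ is the pullback of $\sum\{r_i^2=1\}$. It cancels the poles of the forms $dr_i/(1-r_i^2)$, so $\omega$ generates $\omega_W$. This generator is holomorphic on a resolution, which means that $W$ has canonical singularities. They are rational \cite[Theorem 5.22]{KM}, so $h^{p,0}(W)=h^p(W,\sO_W)$. The Leray spectral sequence gives the stated values.

It remains to prove invariance, which we do on $W'$. Regard $F$ as a function of $h_1,h_2$ on the plane $\sum h_m=E$. Then
\[
\partial_1F=4h_2h_3+\xi-A_1^2,\qquad\partial_2F=4h_1h_3+\xi-A_2^2 .
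\]
On the fibers over $B$, let $\theta=dh_1/\partial_2F=-dh_2/\partial_1F$. Up to a fixed sign this is the residue of $dh_1\wedge dh_2/F$. By \eqref{eq:xieta},
\[
d\xi=-4(h_2\,\partial_2F-h_1\,\partial_1F)\,\theta=4\eta\,\theta,
\]
so that $\omega=4G\,dr_0\wedge\dots\wedge dr_3\wedge\theta$. A transposition in $S_4$ fixes $G$ and $F=16(\Delta-G)$. It exchanges two of the $h_m$, so it changes the sign of $\theta$. It exchanges two of the $r_i$ and negates all four, so it also changes the sign of $dr_0\wedge\dots\wedge dr_3$. Hence it fixes $\omega$.
\end{proof}

\section{The birational type of the moduli space}\label{sec:moduli}

By Theorem \ref{thm:lines}, the lines in Theorem \ref{thm:SS}(c) are those given by general elements of $L_0$. We first examine when two solutions over the same line give the same surface.

\begin{lemma}\label{lem:linear}
Let $a\in L_0$ be general. Let $s,s'\in\sS(a)$ be linearly independent, and suppose that $(a,s)$ and $(a,s')$ are admissible and give the same marked surface $X$. Then all but finitely many admissible points of the line through $[s]$ and $[s']$ in $\PP(\sS(a))$ give $X$.
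\end{lemma}

\begin{proof}
We have two standard resolutions of $R(X)$, with generators $x,y,z$ and $x',y',z'$. By Lemma \ref{lem:intrinsic}, $y_i'=\tau_iy_i$ and $z_i'\equiv\mu_iz_i$ modulo quadratic forms in $x$. Then \eqref{eq:six} gives
\[
\mu_i\,a_{ij}(x')=\tau_i\tau_j\,a_{ij}(x).
\]
So the substitution $x\mapsto x'$ fixes the configuration of $a$, and it is a scalar by Proposition \ref{prop:Z}. Using the action of $\CC^*$ on the graded ring $R(X)$, we may assume $x'=x$. Then $\mu_i=\tau_i\tau_j$ for all $j\ne i$. Thus all $\tau_i$ have the same value $\tau$, and $\mu_i=\tau^2$. By Lemma \ref{lem:action} we may replace $s$ by a non-zero multiple and assume $\tau=1$.

Now both complexes are minimal resolutions of the same $S$-module, and the identity lifts to an isomorphism $\alpha$ between them. Modulo $x_0,x_1$ it is an automorphism of $\bar F^{(0)}\oplus\bar F^{(1)}\oplus\bar F^{(2)}$. It preserves the summands, since they live in different degrees modulo 3. Each term of a summand is generated in a single degree, so an automorphism of a summand is determined by its effect on the module resolved. Hence $\alpha$ induces the identity on $\bar F^{(0)}$ and $\bar F^{(1)}$. On $\bar F^{(2)}$, the dual of $\bar F^{(0)}$, it induces a scalar $\lambda$. For degree reasons, its components on $F_1$ and $F_1^*(-17)$ are
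\[
\alpha_1=\begin{pmatrix}1&0&\ast\\0&1&0\\0&0&\lambda\end{pmatrix},\qquad
\alpha_2=\begin{pmatrix}\lambda&0&0\\0&1&0\\\ast&0&1\end{pmatrix}.
\]
The $(3,2)$ block of $\alpha_1d_2(s)=d_2(s')\alpha_2$ says that $\lambda p=p$. We have $p\ne0$, because $ab_3+b_1p=0$, $a\neq0$, and the rows of $b_3$ are linearly independent over $\CC$. So $\lambda=1$.

Write $\alpha_1=1+N_1$ and $\alpha_2^{-1}=1+N_2$. Then $N_1^2=N_2^2=0$. Also $N_1d_2(s)N_2=0$, as the $(3,3)$ block of $d_2$ vanishes. Consequently
\[
d_2\bigl(s+u(s'-s)\bigr)=(1+uN_1)\,d_2(s)\,(1+uN_2)\qquad\text{for all }u\in\CC .
\]
In a standard resolution $d_1^t$ is the kernel of $d_2$. So equivalent matrices $d_2$ give isomorphic $S$-modules $\coker d_1$. By Theorem \ref{thm:SS}(a) they give the same marked surface.
\end{proof}

\begin{theorem}\label{thm:marked}
The variety $\Mm$ is birational to $\PP^3\times W$. The projection $\Mm\dashrightarrow W$ sends a marked surface to the class of its configuration. The action of $S_4$ on markings preserves $\Mm$, and the projection is equivariant.
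\end{theorem}

\begin{proof}
Let $\sP$ be the $\PP^3$-bundle with fibers $\PP(\sS(a))$ over a dense open subset of $L_0$. By Theorem \ref{thm:SS} and Lemma \ref{lem:action} we have a dominant rational map $\Phi\colon\sP\dashrightarrow\Mm$. More generally, the admissible pairs form a constructible set, and the classifying map is a morphism on each piece of a suitable stratification of it. We may therefore count dimensions as usual.

Since $\dim\Mm=8$ and $\dim W=5$, the part of $\sP$ over a general fiber of $\rho$ has an image of dimension at least 3. That fiber is one $\Gamma$-orbit, so by Lemma \ref{lem:action} the image lies in $\sX(a)$ for each $a$ in the orbit. By Theorem \ref{thm:SS}(b), the set $\sX(a)$ is parametrized by the admissible points of $\PP(\sS(a))\cong\PP^3$. Hence, for general $a$, the restriction of $\Phi$ to $\PP(\sS(a))$ is generically finite. It is injective on the open set where it is quasi-finite, because otherwise Lemma \ref{lem:linear} would give a contracted line meeting this set.

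Choose a rational section $\varsigma$ of $\rho$ over $\QQ$. After translating it by a general element of the Zariski dense subgroup $\Gamma(\QQ)$, we may assume that all statements about general $a$ hold at the general point of its image. The bundle $\varsigma^*\sP$ is the projectivization of a vector bundle, so it is birational over $\QQ$ to $\PP^3\times W$. The induced map
\begin{equation}\label{eq:param}
\varsigma^*\sP\dashrightarrow\Mm
\end{equation}
is injective on a dense open set. Indeed, the marked surface determines the point of $W$ by Lemma \ref{lem:intrinsic}, and we have just treated the fibers. Both varieties are irreducible of dimension 8, so \eqref{eq:param} is birational.

Finally, renumber the base points of a general $X\in\Mm$ by a fixed permutation. By Lemma \ref{lem:intrinsic} its configuration is permuted, and is again a general point of $Z_U$. By Lemmas \ref{lem:torus} and \ref{lem:action} the new marked surface lies in $\sX(\varsigma(w))$ for a general $w\in W$. The union of these sets over a small open subset of $W$ is contained in $\Mm$ up to a subset of dimension at most 7. The renumbered surfaces form an irreducible family of dimension 8, so they lie in $\Mm$. Equivariance follows from Lemma \ref{lem:intrinsic}.
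\end{proof}

\begin{theorem}\label{thm:main}
The component $\sM$ of the moduli space of simply connected numerical Godeaux surfaces satisfies
\[
h^{5,0}(\sM)=1,\qquad h^{p,0}(\sM)=0\quad\text{for }p\ne0,5 .
\]
In particular, $\sM$ is neither unirational nor rationally connected. Its maximal rationally connected fibration is $\sM\dashrightarrow W/S_4$. The general fiber is a rational threefold, and the base is a fivefold of Kodaira dimension 0.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:marked}, $\sM$ is birational to $\Mm/S_4$. Let $Y$ be a smooth projective $S_4$-equivariant model of $\Mm$. By Theorems \ref{thm:marked} and \ref{thm:CY}, the holomorphic forms of positive degree on $Y$ are the multiples of the pullback of $\omega$, and they are invariant. The quotient $Y/S_4$ has rational singularities. So $h^{p,0}(\sM)=\dim H^p(Y,\sO_Y)^{S_4}$, and Hodge symmetry gives the stated values. A smooth projective variety which is unirational or rationally connected has no non-zero holomorphic forms of positive degree.

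The same argument gives $h^{5,0}(W/S_4)=1$. The Kodaira dimension of $W/S_4$ is at most that of $W$, so it is 0. In particular $W/S_4$ is not uniruled. As $S_4$ acts faithfully on $W$, the general fiber of $\sM\dashrightarrow W/S_4$ is birational to a fiber of $\Mm\dashrightarrow W$, hence to $\PP^3$. A fibration with rationally connected fibers and non-uniruled base is the maximal rationally connected fibration.
\end{proof}

\begin{corollary}
A unirational subvariety of $\sM$ through a very general point has dimension at most 3. Its general members all arise from a single line in $Q$.
\end{corollary}

\begin{proof}
No rational curve passes through a very general point of $W/S_4$. So the subvariety is contained in a fiber of $\sM\dashrightarrow W/S_4$.
\end{proof}

\section{Surfaces over the rational numbers}\label{sec:points}

Theorem \ref{thm:main} rules out the usual way of producing a dense set of rational points. We use the elliptic fibration instead, following a well-known method (see for example \cite{HT}).

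\begin{lemma}\label{lem:section}
The section $P$ of $\pi\colon W\to B$ given by $\xi=A_3^2$, $\eta=EA_3^2-\Pi+16G$ has infinite order.
\end{lemma}

\begin{proof}
At the point $r=(\infty,0,0,\sqrt3/2)$ of $B$ we have $g=(0,1,1,4)$. So $E=6$, $(A_1,A_2,A_3)=(-4,-4,2)$ and $G=H=0$. By \eqref{eq:psi} the fiber is the cuspidal cubic $\eta^2=\xi^3$, and $P$ meets it in the smooth point $(4,-8)$. Near this point of $B$, the section $P$ therefore lies in the group scheme of smooth points of the fibers. It specializes to a non-zero element of the additive group, so it is not a torsion section.
\end{proof}

\begin{theorem}\label{thm:dense}
The simply connected numerical Godeaux surfaces which are defined over $\QQ$, with all four bicanonical base points rational, are Zariski dense in $\sM$. Moreover, $\sM$ contains infinitely many unirational divisors.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:section}, the multiples of $P$ give infinitely many prime divisors on $W$, each birational to $B$ over $\QQ$. All but finitely many of them give prime divisors on $\varsigma^*\sP$ which are rational over $\QQ$. Their union is Zariski dense, so the $\QQ$-points of $\varsigma^*\sP$ are Zariski dense. The map $\varsigma^*\sP\dashrightarrow\sM$ is dominant and generically finite, which proves the second claim.

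For an admissible $\QQ$-point, the matrix $d_2$ has rational coefficients. Its kernel, the module $\coker d_1$ and the support of this module in $\PP(2^2,3^4)$ are then defined over $\QQ$. So are the normalization of the support and its minimal resolution $X$. Each $p_i$ is rational, being the only point of $X$ over a coordinate point.
\end{proof}

\section*{Summary}

The eight moduli of the dominant family split as $3+5$. Three come from the linear step of the construction and vary freely. The other five describe twelve distinguished curves in the bicanonical pencil, and they vary in the Calabi--Yau fivefold $W$. The volume form of $W$ does not depend on the marking, so it obstructs every rational parametrization of $\sM$. There are, however, infinitely many unirational families with seven moduli over $\QQ$, and their union is Zariski dense. We have not discussed whether $\sM$ contains every numerical Godeaux surface with trivial torsion, and none of our results depends on this.

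\end{document}
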